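# The Tits alternative for analytic area-preserving diffeomorphisms of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a group of analytic area-preserving diffeomorphisms, isotopic to the identity, of a compact oriented surface. Suppose $G$ has an infinite normal subgroup containing no non-abelian free group. We prove that $G$ is virtually abelian, except on the torus, where it is virtually metabelian. This extends a theorem of Franks and Handel and proves their conjectured Tits alternative in every genus. We also show that every group of smooth area-preserving pseudo-rotations of $S^2$ is isomorphic to a subgroup of $SO(3)$.

## 1. Introduction

Let $M$ be a compact connected oriented analytic surface, possibly with boundary, with a smooth area form $\mu$ of total area $1$. For $r=\infty,\omega$, let $\mathrm{Symp}^r(M)$ be the group of $C^r$ diffeomorphisms that preserve $\mu$ and are isotopic to the identity. Write $F_2$ for the free group of rank two.

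A subgroup has *full support of finite type* if, for each of its elements $g\ne \mathrm{id}$, the set $\mathrm{Fix}(g)$ has empty interior, and both it and its complement have finitely many components. Subgroups of $\mathrm{Symp}^\omega(M)$ have this property [FH, Prop. 1.2].

### Previous results

Franks and Handel proved that if $M$ has **genus zero**, and $G\le \mathrm{Symp}^\infty(M)$ has full support of finite type and an infinite normal **solvable** subgroup, then $G$ is virtually abelian [FH, Thm. 1.5].

They conjectured that, for every $M$, each finitely generated subgroup of $\mathrm{Symp}^\omega(M)$ is virtually solvable or contains $F_2$ [FH, Conj. 1.11]. The best partial results I know are these.

- The conjecture holds in genus zero for groups containing an element of infinite order with zero entropy and at least three periodic points [FH, Thm. 1.12].
- A group of surface diffeomorphisms containing an Anosov map contains a free subgroup or virtually preserves one of the map's invariant foliations (Hurtado and Xue [HX]).
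- A finitely generated subgroup of $\mathrm{Symp}^\infty(S^2)$ of **bounded exponent** is finite (Hurtado, Kocsard and Rodríguez Hertz [HKR]).

### New results

**Theorem A.** *Let $M$ have any genus, and let $N$ be an infinite normal subgroup of $G$. Assume one of the following.*

1. *$G\le \mathrm{Symp}^\omega(M)$, and $N$ does not contain $F_2$.*
2. *$G\le \mathrm{Symp}^\infty(M)$ has full support of finite type, and $N$ is solvable.*

*Then $G$ is virtually abelian if $M\neq\mathbb T^2$, and virtually metabelian if $M=\mathbb T^2$.*

The exception is necessary. The maps $(x,y)\mapsto(x+a,\,y+\varphi(x))$, with $\varphi$ analytic and periodic, form a metabelian group that is not virtually abelian.

**Corollary B.** *Every group of analytic $\mu$-preserving diffeomorphisms of $M$ is virtually solvable or contains $F_2$. In particular, the Franks–Handel conjecture holds.*

Neither finite generation nor isotopy to the identity is assumed in Corollary B. The next result does not need analyticity.

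**Theorem C.** *Let $G\le\mathrm{Symp}^\infty(S^2)$, and suppose every non-trivial element of $G$ has exactly two fixed points. Then $G$ is isomorphic to a subgroup of $SO(3)$. Consequently every finitely generated torsion subgroup of $\mathrm{Symp}^\infty(S^2)$ is finite, with no assumption on the exponent.*

### Background

Let $\bar M$ be the closed surface obtained by collapsing each boundary circle to a point. Let $\mathcal H\le\mathrm{Symp}^\infty(M)$ consist of the maps that are Hamiltonian on $\bar M$, meaning that some isotopy from the identity has zero mean rotation vector. This subgroup is normal with abelian quotient, and it is the whole group in genus zero. A cycle sweeps out zero area under such an isotopy. Hence:

**(Flux)** If $k\in\mathcal H$ and $c$ is a $1$-cycle in $\operatorname{int}M$, every integral $2$-chain with boundary $kc-c$ has integer area.

Call $f\in\mathcal H$ *twisting* if it has zero topological entropy and periodic points of arbitrarily large period. We use the following known facts.

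**(F1)** In positive genus, every non-trivial $f\in\mathcal H$ has a contractible fixed point in $\bar M$ [Ma, L1] and periodic points of arbitrarily large period [L2].

**(F2)** In genus zero, a non-trivial element of zero entropy is twisting or has exactly $\chi(M)$ fixed points [FH, proof of Prop. 5.4]. If moreover $M\ne S^2$, a group whose non-trivial elements all have exactly $\chi(M)$ fixed points is abelian [FH, Lemma 5.7].

**(F3)** Let $G$ have full support of finite type. The centralizer in $G$ of an element of positive entropy is virtually cyclic ([K2], [FH, Prop. 1.3]). If such an element lies in a normal abelian subgroup, then $G$ is virtually cyclic [FH, Prop. 3.3].

Sections 2, 3 and 4 treat positive entropy, twisting elements and pseudo-rotations. Section 5 combines them.

## 2. Positive entropy

In this section all diffeomorphisms are analytic.

**Theorem 2.1.** *If $N\le\mathcal H\cap\mathrm{Symp}^\omega(M)$ contains an element $f$ of positive entropy, then $N$ is virtually cyclic or contains $F_2$.*

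The idea is as follows. If translates of the invariant manifolds of a saddle cross enough, ping-pong gives a free group. If infinitely many translates fail to cross, we find many nearly parallel copies of one homoclinic loop, and these contradict (Flux).

### 2.1. Leaves and tubes

By Katok [K1], an iterate of $f$ has a horseshoe. Choose a periodic point $p$ that is not a stable or unstable boundary point of the horseshoe, and replace $f$ by an iterate. Then $p$ is a fixed saddle with positive eigenvalues, and each branch $U^\pm$ of $U=W^u(p)$ has a transverse intersection with each branch $S^\pm$ of $S=W^s(p)$.

A *leaf* is an image of $U$ or $S$ under $\mathrm{Symp}^\omega(M)$. It is an injectively immersed analytic line, and its *arcs* are the images of parameter intervals. By the inclination lemma, both halves of a leaf have infinite length. Also, each compact arc of a leaf is a $C^1$ limit, from either side, of other arcs of that leaf. Two leaves *cross* if an arc of one passes through an arc of the other, from one side to the other, at an isolated intersection point.

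**Lemma 2.2.** *Compact arcs of distinct leaves meet in finite sets. Any two leaves are equal, are disjoint, or cross.*

*Proof.* If two compact arcs meet in an infinite set, they share a subarc. The arclength parametrizations of the two leaves, for an analytic metric, are analytic and defined on all of $\mathbb R$. So the leaves are equal.

If distinct leaves $L,L'$ meet, a short arc of $L$ starts on an arc of $L'$ and leaves it to one side. Other arcs of $L'$ accumulate from that side, and one of them locally separates the endpoints of the short arc. One of the finitely many intersections with it is a crossing. ∎

**Lemma 2.3.** *The stabilizer of $(U,S,p)$ in $\mathrm{Symp}^\omega(M)$ is virtually cyclic.*

*Proof.* Pass to the subgroup preserving each branch. Partially order $U^+\cap S^+$ by declaring $q\le q'$ when $q$ precedes $q'$ on both branches, starting from $p$. By Lemma 2.2 each point has finitely many predecessors, so minimal points exist.

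Order the minimal points along $U^+$. Their order along $S^+$ is the opposite one, so only finitely many lie between any two. They form an $f$-invariant set, which is therefore order-isomorphic to $\mathbb Z$. The group acts on it by translations. An element acting trivially fixes a sequence in $U$ converging to $p$, so it fixes $U$ pointwise. Since $U$ accumulates on itself, this element is the identity by analyticity. ∎

A *tube* along a compact arc is a smoothly embedded rectangle $[0,1]\times[-1,1]$ whose core $[0,1]\times\{0\}$ is that arc. Its *ends* are $\{0,1\}\times[-1,1]$, and its *sides* are the other two edges. A path *runs through* the tube if a subpath joins the two ends within the tube, avoiding the sides. It *cuts across* the tube if a subpath joins the two sides within the tube. Subpaths may be traversed in either direction.

**Lemma 2.4.** *Let $W$ be a tube along an arc of $S$, and $T$ a tube along an arc of $U$. For all large $n$, the map $f^n$ takes every path cutting across $W$ to a path running through $T$. The symmetric statement holds for $f^{-1}$.*

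*Proof.* Use a topological chart at $p$ in which $f(x,y)=(2x,y/2)$. After making $W$ thinner, some $f^jW$ lies in the chart, with one side in $\{x>\delta\}$ and the other in $\{x<-\delta\}$. Given $\delta'>0$, all sufficiently high iterates of our paths then cross $[-1,1]\times[-\delta',\delta']$ horizontally. For small $\delta'$, a fixed further iterate takes every such crossing through $T$. ∎

The next argument is ping-pong on paths, as in [FH, Lemma 7.3].

**Lemma 2.5.** *If each of $U,S$ crosses each of $hU,hS$, then $f$ and $g=hfh^{-1}$ generate a group containing $F_2$.*

*Proof.* Fix one reference tube along $U$ and one along $S$. Let $d>0$ be less than the distance between the ends of either. Consider the eight ordered pairs $(L,L')$ with one leaf from $\{U,S\}$ and the other from $\{hU,hS\}$. For each pair, choose near a crossing a tube $T_{L,L'}$ along $L$, of diameter less than $d$, such that every path running through it cuts across a fixed tube along $L'$.

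By Lemma 2.4, for all large $m$, the map $f^m$ takes any path running through a tube $T_{L,S}$ to one running through all the chosen tubes along $U$. The analogous statements hold for $f^{-m}$ and $g^{\pm m}$.

Fix $n$ large. A non-trivial word in $f^n,g^n$ is conjugate to a reduced word $w$ that begins and ends with a power of $f$. Let $\eta$ be the core of $T_{hU,S}$ if the first power applied is positive, and the core of $T_{hU,U}$ otherwise. By induction, $w\eta$ runs through a reference tube. Its diameter exceeds that of $\eta$, so $w\ne\mathrm{id}$. ∎

### 2.2. An area obstruction

Choose transverse intersection points $q_\pm\in U^+\cap S^\pm$. Choose also a small rectangle $R$ bounded by two arcs of $U$ and two arcs of $S$ meeting transversally. Take compact arcs $a\subset U$ and $s\subset S$ whose interiors contain $p$, $q_\pm$ and the respective edges of $R$.

Fix tubes $T_u$ along $a$ and $T_s$ along $s$. Choose them so that, at $p$, at $q_\pm$ and at the corners of $R$, they overlap in a small square that is a full-width piece of both. Make them so thin that $\mu(T_u)+\mu(T_s)<1$ and that, for some $\varepsilon>0$, the complement of $T_u\cup T_s$ has area greater than $2\varepsilon$ both inside and outside $R$.

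**Lemma 2.6.** *If $\eta$ runs through $T_u$ and $\zeta$ runs through $T_s$, then they intersect, and $\eta\cup\zeta$ lies in no closed disc of area at most $2\varepsilon$.*

*Proof.* The subpaths running through the tubes meet in each corner square of $R$. So their union contains a loop homotopic to $\partial R$ in $T_u\cup T_s$. A disc of area at most $2\varepsilon$ misses points $x,y\notin T_u\cup T_s$, one inside $R$ and one outside. The loop is not contractible in $M\setminus\{x,y\}$, so it does not lie in the disc. ∎

**Lemma 2.7.** *Given compact arcs $\alpha\subset U$ and $\sigma\subset S$, there is $K$ such that no family $k_1,\dots,k_K\in\mathcal H$ satisfies all of the following.*

1. *Each $k_i\alpha$ runs through $T_u$, and each $k_i\sigma$ runs through $T_s$.*
2. *The leaves $k_iU$ are pairwise equal or disjoint.*
3. *The arcs $k_i\sigma$ have pairwise disjoint interiors.*

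*Proof.* Consider such a family. Choose subarcs $a_i\subset k_i\alpha$ and $s_i\subset k_i\sigma$ that join the ends of $T_u$ and $T_s$, respectively, and otherwise lie in their interiors. Each divides its tube in two. Any two $a_i$ coincide or have disjoint interiors. Any two $s_i$ have disjoint interiors.

Let $\gamma^\pm$ be the loop that goes from $p$ to $q_\pm$ along $U$ and returns along $S$. Take the pieces of $T_u$ and $T_s$ from the square at $p$ to the square at $q_\pm$, inclusive, and glue them along these two squares only. This gives an annulus $\mathcal A^\pm$, immersed in $M$, with core $\gamma^\pm$ and area less than $1$.

Use the direction of $\gamma^\pm$ to define the left of $a_i$ in $T_u$ and the left of $s_i$ in $T_s$. Define $E_i^\pm\subset\mathcal A^\pm$ as follows.

- Outside the two squares, take the points to the left of $a_i$ in the $T_u$ piece, and those to the left of $s_i$ in the $T_s$ piece.
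- In a square where $\gamma^\pm$ turns left, take the points to the left of both arcs.
- In a square where it turns right, take the points to the left of at least one.

These rules agree along the edges of the squares. The set $E_i^\pm$ contains a neighbourhood of the left boundary $\lambda^\pm$ of $\mathcal A^\pm$ and misses a neighbourhood of the right boundary. As a chain in $M$, it therefore has boundary $c_i^\pm-\lambda^\pm$, where $c_i^\pm$ is a cycle carried by $a_i\cup s_i$ with coefficients in $\{0,1,-1\}$.

The graph $\alpha\cup\sigma$ is finite, so the pair $(k_i^{-1}c_i^+,k_i^{-1}c_i^-)$ has finitely many possible values. If $K$ exceeds their number, two indices $i\neq j$ give the same pair. By (Flux), both chains $E_j^\pm-E_i^\pm$ have integer area.

Exchanging $i$ and $j$ if necessary, assume that the left of $a_i$ is contained in the left of $a_j$. The loops $\gamma^+$ and $\gamma^-$ traverse $U$ in the same direction and $S$ in opposite directions. So for one choice of sign, the left of $s_i$ is also contained in the left of $s_j$. For that sign $E_i^\pm\subset E_j^\pm$. The difference has positive area, because $s_i$ and $s_j$ are disjoint between the squares. Its area is less than $1$, a contradiction. ∎

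### 2.3. Boxes

By the inclination lemma, there is a closed rectangle $B$ around $p$, of area at most $\varepsilon$, with the following properties. Its horizontal edges lie in $U$ and its vertical edges lie in $S$. The set $B\cap f^{-1}B$ is a full-height subrectangle missing the vertical edges of $B$. The set $B\cap fB$ is a full-width subrectangle missing the horizontal edges.

Put $B_n=f^nB$. Then:

$$\text{the vertical edges of }B_{n+1}\text{ miss }B_n,\quad\text{and the horizontal edges of }B_n\text{ miss }B_{n+1}.\tag{1}$$

Call the sets $gB_n$, for $g\in\mathrm{Symp}^\omega(M)$, *boxes*. **No leaf lies in a box.** Indeed, if $U$ did, then $f^n(a\cup s)$ would lie in a slightly larger disc for large $n$, contradicting Lemma 2.6. The same argument applies to $S$.

A *u-run* of $B_n$ is a path in $B_n$ from $B_n\cap B_{n-1}\cap B_{n-2}$ to a vertical edge of $B_n$. An *s-run* of $B_n$ is a path in $B_n$ from $B_n\cap B_{n+1}\cap B_{n+2}$ to a horizontal edge. Runs of $gB_n$ are the images of these under $g$.

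Every u-run of $B$ cuts across one of two fixed thin tubes along the vertical edges of $B_{-1}$. By Lemma 2.4, for large $n$ all u-runs of $B_n$ run through any prescribed tube along $U$. Taking many disjoint tubes near a fixed arc of $U$ shows that their lengths tend to infinity, uniformly, as $n\to\infty$. The symmetric statements hold for s-runs.

Fix an even $C>0$ such that

$$\text{u-runs of }B_{C/2}\text{ run through }T_u,\quad\text{and s-runs of }B_{-C/2}\text{ run through }T_s.\tag{2}$$

Lemma 2.6 then gives, for all $g$ and $n$:

**(∗)** *A u-run of $gB_{n+C}$ and an s-run of $gB_n$ intersect, and their union lies in no closed disc of area at most $2\varepsilon$.*

### 2.4. Non-crossing families

**Proposition 2.8.** *Let $h_1,h_2,\ldots\in N$, and suppose no two of the leaves $h_iU$ cross. Then there are only finitely many distinct pairs $(h_iS,h_ip)$.*

*Proof.* Suppose not. Pass to a subsequence for which the pairs are distinct.

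*Constants.* Let $\alpha$ be the arc of $U^+$ from $p$ to its first point on $\partial B_{3C+1}$. Let $\sigma$ be the arc of $S^+$ from $p$ to its first point on $\partial B_{-2C-2}$. These are a u-run and an s-run, respectively. Take $K$ from Lemma 2.7. Put
$$D=3C+4,\qquad Q=\bigcap_{|n|\le D}\operatorname{int}B_n,$$
and fix an integer $\nu>K/\mu(Q)$. We use only $h_1,\dots,h_\nu$. Call an arc *horizontal* if it is an arc of one of the leaves $h_1U,\dots,h_\nu U$.

*Choosing comparable scales.* Let $\sigma^*\subset S$ be a compact arc containing $\sigma$ and the vertical edges of all $B_n$ with $|n|\le D$. The pairs $(h_iS,h_ip)$ are distinct, so there is $n_0$ such that two of the arcs $h_if^{n_0}\sigma^*$ can meet only at a common point $h_ip=h_jp$.

Let $\ell_i(n)$ be the infimum of the lengths of horizontal u-runs of $h_iB_n$. It is finite and tends to infinity with $n$. Choose $\Lambda>\max_i\ell_i(n_0)$, and let $n_i$ be the least $n>n_0$ with $\ell_i(n)\ge\Lambda$. Put $g_i=h_if^{n_i}$ and $B^i_n=g_iB_n$. For all $i,j$,

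$$\text{some horizontal u-run of }B^i_{-1}\text{ is shorter than every horizontal u-run of }B^j_0.\tag{3}$$

By the choice of $\nu$, some point $z$ lies in $K+1$ of the sets $g_iQ$. Keep only these indices.

*Exit times.* Consider the boxes $B^i_n$ with $|n|\le D$. The union of their horizontal edges is a finite disjoint union of compact arcs, because the leaves $h_iU$ are equal or disjoint. The same holds for their vertical edges, by the choice of $n_0$. Neither union separates $M$.

Choose a path $\tau$ from $z$ avoiding all the horizontal edges, and a path $\rho$ from $z$ avoiding all the vertical edges, with neither path contained in any of these boxes. Let $t_i(n)$ and $r_i(n)$ be the first times at which $\tau$ and $\rho$ meet $\partial B^i_n$. By (1), $t_i(n)$ is strictly increasing in $n$, and $r_i(n)$ is strictly decreasing.

For $|m|,|n|\le 2C+2$ we claim:

**(a)** If $r_i(n)<r_j(m)$, then $t_j(m)<t_i(n+C)$, and every horizontal u-run of $B^i_{n+C}$ contains a u-run of $B^j_m$.

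**(b)** If $t_i(n)<t_j(m)$, then every s-run of $B^i_{n-C}$ that misses the vertical edges of $B^j_m$ contains an s-run of $B^j_m$.

To prove (a), note that $\zeta=\rho[0,r_i(n)]$ is an s-run of $B^i_n$. It lies in the interiors of $B^j_m$, $B^j_{m-1}$ and $B^j_{m-2}$. By (∗), any u-run $\eta$ of $B^i_{n+C}$ meets $\zeta$ and is not contained in $B^j_m$. Taking $\eta=\tau[0,t_i(n+C)]$ gives the inequality.

If $\eta$ is horizontal, follow it from a point of $\zeta$ to its first point on $\partial B^j_m$, in a direction in which it leaves the box. Its leaf is equal to or disjoint from the injectively immersed leaf $h_jU$, so this first point lies on a vertical edge. This proves (a). The proof of (b) is the same, using the u-run $\tau[0,t_i(n)]$.

*Conclusion.* By (3) and (a), for all $i,j$ we have
$$r_j(0)\le r_i(-C-1)<r_i(-C-2).$$
Applying (a) again gives $t_i(-C-2)<t_j(C)$. For $i\ne j$, the arc $g_i\sigma$ misses the vertical edges of $B^j_C$. By (b), it contains an s-run of $B^j_C$.

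Now choose $j$ maximizing $r_j(2C)$. Then $r_i(2C+1)<r_j(2C)$ for all $i$. By (a), the arc $g_i\alpha$ contains a u-run of $B^j_{2C}$.

For the $K$ indices $i\ne j$, put $k_i=(g_jf^{3C/2})^{-1}g_i\in\mathcal H$. By (2), $k_i\alpha$ runs through $T_u$ and $k_i\sigma$ runs through $T_s$. The other two conditions of Lemma 2.7 hold by construction. This contradicts that lemma. ∎

**Lemma 2.9.** *There is no infinite sequence $(h_i)$ such that $h_iU$ fails to cross $h_jS$ for all $i<j$. The same holds with $i>j$.*

*Proof.* Let $Q$ be the component of $\bigcap_{|n|\le C+2}\operatorname{int}B_n$ containing $p$. Let $Q'\subset Q$ be a closed rectangle with edges alternately in $U$ and $S$. Then $\mu(Q')<\mu(Q)$.

We first show that if a connected open set $O$ meets $\operatorname{int}Q'$ and $\mu(O)>\mu(Q')$, then $O$ meets both $U$ and $S$. By the mean ergodic theorem, there is $\kappa>0$ with $\mu(f^nQ'\cap O)\ge\kappa$ for infinitely many $n>0$. Choose a compact connected $O'\subset O$ with $\mu(O')>\mu(Q')$ and $\mu(O\setminus O')<\kappa$.

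Suppose $O$ misses $U$. The edges of $f^nQ'$ lying in $S$ converge to $p\notin O$, so $O'$ misses $\partial(f^nQ')$ for large $n$. Then $O'$ lies inside or outside $f^nQ'$. For infinitely many $n$, both are impossible by area. So $O$ meets $U$, and by symmetry it meets $S$.

Given a sequence as in the statement, three of the sets $h_i(\operatorname{int}Q')$ share a point. Write $U_i=h_iU$ and $S_i=h_iS$. Label the three indices so that none of the pairs $(U_1,S_2)$, $(U_2,S_3)$, $(U_1,S_3)$ crosses.

By the first part of the proof, $U_1$ and $S_3$ both meet $h_2Q$. Neither lies in a box. Since $U_1$ is equal to or disjoint from $S_2$, it contains an s-run of $h_2B_0$. Likewise $S_3$ contains a u-run of $h_2B_C$. By (∗), these runs meet and their union is not an arc. So $U_1$ and $S_3$ are neither disjoint nor equal, and they cross. This is a contradiction. ∎

*Proof of Theorem 2.1.* Suppose $N$ does not contain $F_2$. By Lemma 2.3, it suffices to show that the $N$-orbit of $(U,S,p)$ is finite.

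Otherwise, choose $h_i\in N$ giving distinct triples. By Lemma 2.5, for each $i<j$ one of $h_iU,h_iS$ fails to cross one of $h_jU,h_jS$. By Ramsey's theorem, we may assume that the same one of these four failures occurs for all $i<j$. Lemma 2.9 excludes the two mixed failures. Replacing $f$ by $f^{-1}$ if necessary, we may assume that no two $h_iU$ cross.

By Proposition 2.8, we may pass to a subsequence on which $(h_iS,h_ip)$ is constant. Then no two $h_iS$ cross. Proposition 2.8 for $f^{-1}$ now shows that $(h_iU,h_ip)$ takes finitely many values. This contradicts the choice of the $h_i$. ∎

## 3. Twisting elements

In genus zero, invariant annuli are supplied by the structure theorem used in [FH]. For closed surfaces of positive genus, an invariant annulus theorem appears in [AS, §3.5], where it is credited to forthcoming work of Guihéneuf, Le Calvez, Passeggi and Tal. We prove the version we need from two known results.

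**(LT)** [LT, Thms. A and B] Let a homeomorphism of the open annulus be isotopic to the identity and have no topological horseshoe. The latter holds if it has zero entropy. Fix a lift, and consider the points with relatively compact orbit. Each has a rotation number, and this number is continuous on the non-wandering ones.

Now add the two ends as fixed points. Write $y\to y'$ if, for all neighbourhoods $W$ of $y$ and $W'$ of $y'$, some positive iterate of $W$ meets $W'$. Then all points with relatively compact orbit that lie on cycles of this relation through a given end have the same rotation number.

**(PB)** ([L1]; see [GLP, Thm. 2.1]) Let a homeomorphism of the closed annulus be isotopic to the identity, and suppose every essential simple loop in the interior meets its image. Then every rational strictly between the two boundary rotation numbers is the rotation number of a periodic point.

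**Proposition 3.1.** *Let $f$ be twisting. After replacing $f$ by an iterate, there are an invariant open annulus $A\subset\operatorname{int}M$ and a continuous invariant function $\phi:A\to[0,1]$, equal to $0$ near one end and to $1$ near the other, with these properties for every $t\in(0,1)$.*

1. *The sets $\{\phi<t\}$ and $\{\phi>t\}$ are connected.*
2. *They are separated by a compact invariant set $Z_t\subset\phi^{-1}(t)$. For a fixed lift of $f|_A$, all points of $Z_t$ have the same rotation number, and this number is an injective function of $t$.*

*Proof.* **Step 1: an annular cover.** Let $\bar M$ have genus $g$. Choose a finite invariant set $F\subset\bar M$ containing the collapsed boundary circles, $2g+4$ periodic orbits of distinct periods, and, if $g>0$, a contractible fixed point. Give $P=\bar M\setminus F$ a complete hyperbolic metric of finite area.

By Riemann–Hurwitz, an orientation-preserving periodic homeomorphism of $\bar M$ has at most $2g+2$ orbits of less than maximal length. So the mapping class of $f|_P$ has infinite order. It has no pseudo-Anosov piece, since $f$ has zero entropy. By the Nielsen–Thurston classification, after passing to an iterate, $f$ fixes $F$ pointwise and is isotopic in $P$ to a non-trivial multitwist. Let $\gamma$ be a simple closed geodesic about which it twists.

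Let $\hat P=\mathbb H^2/\langle T\rangle$ be the annular cover associated with $\gamma$. Choose a lift $\tilde f$ commuting with $T$, and let $\hat f$ be the induced map of $\hat P$. The circle at infinity compactifies $\hat P$ to a closed annulus, and $\hat f$ extends to it. The two boundary rotation numbers are distinct integers.

The extension has zero entropy. Indeed, an ergodic measure either lives on a boundary circle or projects to $P$ by a countable-to-one map, which preserves entropy. Adding product collars and applying (LT), we get a rotation number $\rho$ on the closed annulus that is continuous on the non-wandering set $\Omega$.

The cycle $\hat f\gamma-\gamma$ bounds a chain in $\hat P$, and we claim that this chain has zero $\mu$-area. Its projection has multiplicity zero at the points of $F$. Chains in $\bar M$ with the same boundary differ by a multiple of $[\bar M]$. If $g>0$, the projection therefore agrees with the chain swept out by a Hamiltonian isotopy, which has multiplicity zero at the contractible fixed point. If $g=0$, it agrees with $f\Delta-\Delta$, where $\Delta$ is a disc bounded by $\gamma$. Both have zero area.

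It follows that $\mu(\hat fX\setminus X)=\mu(X\setminus\hat fX)$ whenever the open set $X\subset\hat P$ either contains or misses a neighbourhood of each end. In particular, every essential simple loop meets its image. Also:

**(E)** If such an $X$ is forward or backward invariant, then $\overline X$ is invariant.

**Step 2: a relatively compact invariant open set.** By (LT), points of $\hat P$ with relatively compact orbit that lie on cycles through an end have at most two rotation numbers. Choose a non-integer $r$, different from these, between the boundary rotation numbers.

By (PB), there are periodic points with distinct rotation numbers tending to $r$. Let $x$ be an accumulation point of them. Its orbit lies in the compact set $\Omega\cap\rho^{-1}(r)\subset\hat P$. Thus $x$ lies on no cycle through an end.

We claim that some neighbourhood of $x$ has relatively compact orbit. If not, (E) shows that neither half-orbit of any neighbourhood is relatively compact. So there are ends $e,e'$ with $e\to x\to e'$. Then $e\neq e'$, and neither $e'\to e$ nor $e'\to x$ holds. Hence some neighbourhood of $e'$ has a forward orbit $X$ missing neighbourhoods of $e$ and $x$. By (E), $\overline X$ is invariant. This contradicts $x\to e'$ and proves the claim.

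Let $W$ be a small open disc about $x$. Its orbit has finite area, so the closure of that orbit lies in $\Omega$. Shrink $W$ so that $\overline{\rho(W)}$ contains no integer. Note that $\rho$ is not constant on $W$.

**Step 3: an embedded annulus.** We use the observation of [FH, Lemma 4.3]:

**(C)** The function $\rho$ is constant on any relatively compact, periodic, connected, inessential open set $V\subset\hat P$.

Indeed, a lift of $V$ has finite area and is preserved by some $\tilde f^mT^{-l}$. Recurrence gives $\rho=l/m$ almost everywhere on $V$, and $\rho$ is continuous there.

By (C), the component $O$ of the orbit of $W$ containing $W$ is essential, and hence invariant. Adding the compact components of its complement gives a relatively compact invariant open annulus $A$. The components of $A\setminus\overline O$ are periodic and inessential, with frontier in $\overline O$. By (C), $\rho(A)\subset\overline{\rho(W)}$. So $\rho$ takes no integer value on $A$.

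We show that $A$ projects injectively to $P$. Suppose $y$ and $Ry$ both lie over $A$, where $R\notin\langle T\rangle$ is a deck transformation. Let $\tilde\gamma$ be the axis of $T$, and put $R_n=\tilde f^nR\tilde f^{-n}$. The points $\tilde f^n(Ry)=R_n\tilde f^ny$ stay a bounded distance from the geodesics $R_n\tilde\gamma$.

The endpoints of $R_n\tilde\gamma$ are the images under $\tilde f^n$ of those of $R\tilde\gamma$. Since $\gamma$ is simple, both lie over the same boundary circle. Projecting orthogonally to $\tilde\gamma$ shows that $Ry$ has the rotation number of that circle. This is an integer, a contradiction. So we may regard $A$ as a subset of $M$.

**Step 4: the function.** For $y\in A$ and $\delta>0$, consider the component of $A\cap\{|\rho-\rho(y)|<\delta\}$ containing $y$. It is periodic, and $\rho$ is not constant on it, so it is essential by (C). We can therefore find essential simple loops $c_0,c_1\subset A$ and an affine function $u$ of $\rho$ with $u<0$ on $c_0$ and $u>1$ on $c_1$.

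For $t\in(0,1)$, let $V_t$ be the component of $A\cap\{u<t\}$ containing $c_0$. Let $K_t$ be the component of $A\setminus V_t$ containing $c_1$. Put $D_t=A\setminus K_t$, and let $Z_t$ be its frontier in $A$. These sets are invariant, because each $c_i$ meets its image.

Both $D_t$ and $K_t$ are connected. The set $Z_t$ lies between $c_0$ and $c_1$ and is contained in the frontier of $V_t$. So it is compact, $u=t$ on it, and the closure of $D_t$ in $A$ lies in $D_{t'}$ for every $t'>t$.

Define $\phi(y)=\inf\{t:y\in D_t\}$, with $\inf\emptyset=1$. This function is continuous and equals $t$ on $Z_t$. The sets
$$\{\phi<t\}=\bigcup_{s<t}D_s,\qquad\{\phi>t\}=\bigcup_{s>t}K_s$$
are connected. ∎

The next proof adapts [FH, Lemmas 6.2 and 7.3], adding the case of a non-separating annulus.

**Proposition 3.2.** *Let $G\le\mathrm{Symp}^\infty(M)$ have full support of finite type, and let $N\trianglelefteq G$ contain a twisting element $f$. Suppose that $N$ does not contain $F_2$, or that all its elements have zero entropy. Then the conclusion of Theorem A holds.*

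*Proof.* Take $A,\phi,c_0,c_1$ as above. If $c_1$ separates $M$, put $\Sigma=M$ and $\hat G=G$. Otherwise let $\Sigma$ be the infinite cyclic cover dual to $c_1$, and let $\hat G$ be the group of all lifts of elements of $G$. It is a central extension of $G$.

Identify $A$ with one lift, and $f$ with the lift preserving it. Extend $\phi$ to $\Sigma$ by $0$ and $1$ on the two sides. The sets $X_t=\{\phi<t\}$ and $Y_t=\{\phi>t\}$ are connected and $f$-invariant.

**Step 1: for $h\in\hat G$ and $t\in(0,1)$, one of $X_t,Y_t$ misses one of $hX_t,hY_t$.**

Suppose not. Put $\phi'=\phi\circ h^{-1}$ and $g=hfh^{-1}$. Choose a point in each of the four intersections. Choose a small compact interval $J$ about $t$ containing none of the values of $\phi$ or $\phi'$ at these points.

By connectedness, there are paths $\beta^-\subset\{\phi'<\min J\}$ and $\beta^+\subset\{\phi'>\max J\}$ along each of which $\phi$ passes from below $J$ to above $J$. Let $\mathcal X$ be the set of paths that have $\phi$-image $J$ and miss $\beta^-$. Define $\beta'^\pm$ and $\mathcal X'$ by exchanging $\phi$ and $\phi'$.

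Define the *width* of a path in $A$ as the horizontal diameter of a lift to the universal cover $\mathbb R\times(0,1)$. A subpath of $\beta^\pm$ can be extended outside $\phi^{-1}(J)$ to join the ends of $A$. So there is a uniform bound on the width of paths in $\phi^{-1}(J)$ that miss either $\beta^-$ or $\beta^+$.

Fix disjoint non-degenerate compact intervals $J_1,J_2\subset J$. Each $\eta\in\mathcal X$ has subpaths $\eta_1,\eta_2$ with $\phi$-images $J_1,J_2$. The path $\eta_l$ has bounded width and meets $Z_s$ for every $s\in\operatorname{int}J_l$. On each $Z_s$, average displacements converge uniformly to its rotation number, since all invariant measures give that average. Using two values of $s$, we see that the width of $f^n\eta_l$ tends to infinity with $|n|$, uniformly in $\eta$.

For large $|n|$, the path $f^n\eta_l$ therefore meets both $\beta^-$ and $\beta^+$. It lies in $\phi^{-1}(J)$, so it misses $\beta'^-$. Hence it contains a member of $\mathcal X'$. Symmetrically, $g^n$ takes every member of $\mathcal X'$ to a path containing a member of $\mathcal X$.

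Fix $n$ large, and take $\eta_0\in\mathcal X$ contained in $\beta^+$. If a reduced word $w$ in $f^n,g^n$ begins and ends with a power of $f$, then $w\eta_0$ meets $\phi'^{-1}(J)$, while $\eta_0$ does not. So $f^n$ and $g^n$ generate $F_2$. This group has trivial centre, so it injects into $N$.

Moreover, $g^nf^n$ realizes every finite itinerary in the sets $\phi^{-1}(J_1)$ and $\phi^{-1}(J_2)$. These project to disjoint compact subsets of $M$, so $N$ has an element of positive entropy. Both alternatives in the hypothesis are contradicted.

**Step 2: a subgroup preserving levels.** Call $t$ *good* if $\phi^{-1}(t)$ has zero area. All but countably many $t$ are good. Work modulo null sets. By Step 1, for good $t$, any two translates of $X_t$ are nested, are disjoint, or have disjoint complements.

Suppose $\Sigma=M$. Nested translates have the same area, so they are equal. An infinite family of distinct translates would, by Ramsey's theorem, give infinitely many disjoint sets of equal positive area. So $X_t$ has finitely many translates. Fix good $t_1<t_2$, and let $G_0$ be the finite-index subgroup preserving $X_{t_1}$ and $X_{t_2}$. For good $t\in(t_1,t_2)$, the $G_0$-translates of $X_t$ can only be nested, and are therefore equal. By continuity, $G_0$ preserves each level set of $\phi$ with value in $(t_1,t_2)$.

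Suppose $\Sigma\ne M$. Every translate of $X_t$ contains a neighbourhood of the same end of $\Sigma$ and misses a neighbourhood of the other. So the translates are nested. The flux
$$\theta(h)=\mu(hX_t\setminus X_t)-\mu(X_t\setminus hX_t)$$
is a homomorphism $\hat G\to\mathbb R$ independent of $t$. Its kernel $G_0$ preserves every good $X_t$, and hence preserves $\phi$. One generator $\tau$ of the deck group has $\theta(\tau)=1$, so $G_0$ injects into $G$. In this case fix any $0<t_1<t_2<1$.

**Step 3: $G_0$ is abelian.** Suppose $k\neq\mathrm{id}$ is a commutator of two elements of $G_0$, regarded as acting on $M$. For an open interval $I\subset(t_1,t_2)$, put $V=\phi^{-1}(I)\subset A$. This is an open annulus, because its complement in the two-point compactification of $A$ consists of two disjoint non-separating continua. The group $G_0$ preserves $V$ and its ends.

On the prime end compactification of $V$, the commutator $k$ has a lift with zero mean translation number. An area-preserving annulus homeomorphism with such a lift has an interior fixed point [FH, Lemma 4.2]. So $k$ has a fixed point in $V$.

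Now compactify $V$ to a sphere, and let $E$ be the union of $\mathrm{Fix}(k)\cap V$ with the two added points. If $E$ were connected, its complementary components would be discs. They are invariant by the Brown–Kister theorem [BK], have finite area, and contain no fixed point. This contradicts Brouwer's translation theorem. So $E$ is disconnected. Hence either $V$ contains a component of $\mathrm{Fix}(k)$, or some essential simple loop in $V$ misses $\mathrm{Fix}(k)$.

Since $\mathrm{Fix}(k)$ has finitely many components, we can choose $I$ so that $V$ contains none. Take three disjoint open subintervals of $I$. The outer two give essential loops missing $\mathrm{Fix}(k)$, and the middle one gives a fixed point between these loops. Its component lies in $V$, a contradiction.

**Step 4: conclusion.** If $\Sigma=M$, then $G$ is virtually abelian. Otherwise $G$ is metabelian, and it is abelian if every element has a lift in $G_0$.

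In the remaining case, some $h\in\hat G$ isotopic to the identity has $\theta(h)>0$. For good $t$ and large $n$, nestedness gives $h^nX_t\supset\tau^2X_t$ modulo null sets. So $h^nc_1$ lies beyond $\tau c_1$. The loops $c_1$ and $h^nc_1$ are disjoint, isotopic and essential, so they bound an annulus. This annulus contains the fundamental domain between $c_1$ and $\tau c_1$, which must itself be an annulus. Thus $M=\mathbb T^2$. ∎

## 4. Groups of pseudo-rotations

We first prove an algebraic lemma, and then verify its hypotheses using spectral invariants. A *norm* on a group is a symmetric, subadditive, conjugation-invariant function that vanishes at $1$ and is positive elsewhere.

**Lemma 4.1.** *Let $\Gamma$ be a group with a norm and a central involution $-1$. Assume that, for all $g\in\Gamma$ and $n\ge1$,*
$$|{-g}|=1-|g|,\qquad |g^2|=2\min(|g|,1-|g|),\qquad |g^n|=n|g|\ \text{ if }n|g|<1.\tag{4}$$
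*If $\Gamma$ has elements of arbitrarily small positive norm, then $\Gamma/\{\pm1\}$ embeds in $SO(3)$.*

*Proof.* By (4), $g^2=1$ exactly when $g=\pm1$, and $g^2=-1$ exactly when $|g|=\frac12$.

The metric ultrapower of $\Gamma$ is the group of sequences in $\Gamma$, modulo those whose norms tend to zero along a fixed non-principal ultrafilter. It contains $\Gamma$ and satisfies (4), so we may replace $\Gamma$ by it. A sequence $g_m\ne1$ with $|g_m|\to0$ defines a homomorphism from $\mathbb R$ to the ultrapower by
$$T(t)=\big[g_m^{\lfloor t/|g_m|\rfloor}\big].$$
It satisfies $|T(t)|=|t|$ for $|t|\le1$, so $T(1)=-1$. Call the image of a homomorphism with this property a *circle*. We may thus assume that $\Gamma$ contains a circle $T$. Put $i=T(\frac12)$.

The following facts hold for any circle in any group satisfying (4).

**(a) Every left or right coset of $T$ contains a square root of $-1$.** The coset is connected and contains a pair $\pm g$, so it contains an element of norm $\frac12$.

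**(b) The centralizer of $i$ is $T$.** If $g$ commutes with $i$, choose $j\in gT$ with $j^2=-1$. Then $(ij)^2=1$. So $j=\pm i$ and $g\in T$.

**(c) If $kik^{-1}=-i$, then $k$ inverts every element of $T$.** By (b), conjugation by $k$ is a non-trivial continuous automorphism of $T$.

Suppose every conjugate of $i$ is $\pm i$. Then $T$ has index at most two by (b). By (a) and (c), $\Gamma/\{\pm1\}$ is $SO(2)$ or $O(2)$. Both embed in $SO(3)$.

Otherwise some conjugate of $T$ is not contained in $T$. It therefore contains elements $s_m\to1$ that do not commute with $i$. The elements $w_m=i^{-1}s_mis_m^{-1}$ are non-trivial, tend to $1$, and satisfy $iw_mi^{-1}=w_m^{-1}$. Pass to the ultrapower once more. The $w_m$ give a circle $T'$ inverted by $i$, so $k=T'(\frac12)$ anticommutes with $i$. By (c), $tkt^{-1}=t^2k$ for $t\in T$. Thus every element of $Tk$ is conjugate to $k$ by an element of $T$.

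Let $g\in\Gamma$. By (a), choose $j\in gT$ with $j^2=-1$, and then $k'\in Tk$ with $(k'j)^2=-1$. Since $k'^2=-1$, the element $k'$ anticommutes with $j$. It also anticommutes with $i$, so it commutes with $ij$. By (b) for $T'$, we get $ij\in tT't^{-1}$ for some $t\in T$. Hence $g\in TT'T$.

So $\Gamma=TT'T$ is compact and connected. By (4) it has no small subgroups, so it is a Lie group. It is non-abelian, has rank one by (b), and has non-trivial centre. Therefore $\Gamma\cong SU(2)$. ∎

*Proof of Theorem C.* Suppose first that $G$ has bounded exponent. By [HKR], its finitely generated subgroups are finite. These embed in $SO(3)$, so the bound on the exponent bounds their orders. Thus $G$ is finite and embeds in $SO(3)$. From now on assume that $G$ does not have bounded exponent.

The universal cover of $\mathrm{Symp}^\infty(S^2)$ is a double cover. Its central element $-1$ is represented by a full rotation. On this cover, let $c_+$ and $c_-$ be the spectral invariants of the fundamental class and the point class, computed with Hamiltonians of mean zero. They have the following standard properties ([EP], [O], [MS, §12.4]).

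- They are conjugation invariant, $c_\pm(1)=0$, and $c_-(g)=-c_+(g^{-1})$.
- We have $c_+(gh)\le c_+(g)+c_+(h)$ and $c_+(gh)\le c_-(g)+c_-(h)+1$. The second is the triangle inequality for the quantum square of the point class, which is the fundamental class shifted by the area $1$.
- Each of $c_\pm(g)$ is, modulo $1$, the action of a fixed point. The action of that point for $g^n$ is $n$ times its action for $g$.
- If a time-independent $H$ generates $g$, then $|c_\pm(g)|\le\max|H|$.
- The number $|g|:=c_+(g)-c_-(g)$ is positive for $g\neq\pm1$.

The full rotation is generated by a height function with range $[-\frac12,\frac12]$, and all its actions are $\frac12$ modulo $1$. Since $0=c_+(1)\le2c_+(-1)$, we get $c_\pm(-1)=\pm\frac12$.

The second triangle inequality gives $c_+(-g)\le c_-(g)+\frac12$. The first, applied to $-1=(-g)g^{-1}$, gives the reverse inequality. Using the resulting equality for both $g$ and $-g$, we obtain
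$$|{-g}|=1-|g|.$$
Thus $|\cdot|$ is a norm satisfying the first identity in (4).

Let $\Gamma$ be the preimage of $G$, and let $g\in\Gamma\setminus\{\pm1\}$. Put $a=c_+(g)$, $b=c_-(g)$ and $\theta=a-b$. Since $0<\theta<1$, the numbers $a$ and $b$ represent the actions of the two different fixed points. Hence
$$c_\pm(g^n)\in\{na,nb\}+\mathbb Z.\tag{5}$$
This also holds when $g^n=\pm1$, because then all points have the same action modulo $1$.

We show by induction that $c_+(g^n)=na$ whenever $n\theta\le1$. For $n\ge2$, subadditivity gives
$$na-\theta=c_+(g^{n-1})-c_+(g^{-1})\le c_+(g^n)\le na.$$
Since $\theta<n\theta\le1$, the only number allowed by (5) in this interval is $na$. Applying the same argument to $g^{-1}$, we find that $|g^n|=n|g|$ whenever $n|g|\le1$. The case $n=2$, applied to $g$ or $-g$, gives the middle identity of (4). So (4) holds on $\Gamma$.

Given $K$, take $g$ whose image in $G$ has order greater than $K$, possibly infinite. By Dirichlet's theorem, some $n$ with $1\le n\le K$ has $n\theta$ within $1/K$ of an integer. Since $g^n\neq\pm1$, (5) shows that one of $\pm g^n$ has norm in $(0,1/K]$. Lemma 4.1 now embeds $G$ in $SO(3)$.

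Finally, a non-trivial orientation-preserving diffeomorphism of $S^2$ of finite order has exactly two fixed points. So a finitely generated torsion subgroup of $\mathrm{Symp}^\infty(S^2)$ is linear, and it is finite by Schur's theorem. ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Put $N_0=N\cap\mathcal H$, which is normal in $G$. If $N_0$ contains a twisting element, Proposition 3.2 applies. Assume that it contains none.

**Case 1: $N_0$ contains an element $f$ of positive entropy.** Under hypothesis 1, $N_0$ is virtually cyclic by Theorem 2.1. So some $\langle f^m\rangle$ with $m\ge1$ is characteristic in $N_0$. A subgroup of index at most two in $G$ then centralizes $f^m$, and $G$ is virtually cyclic by (F3).

Under hypothesis 2, the genus zero case is the theorem of Franks and Handel. In positive genus, every non-trivial element of $N_0$ has positive entropy by (F1). Apply (F3) to the last non-trivial derived subgroup of $N_0$.

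**Case 2: all elements of $N_0$ have zero entropy, and $M$ has genus zero.** Here $N_0=N$, and by (F2) every non-trivial element of $N$ has exactly $\chi(M)$ fixed points. If $M\ne S^2$, then $N$ is abelian. If $M=S^2$, then $N$ embeds in $SO(3)$ by Theorem C, so it is virtually solvable by Tits' theorem [T]. In both cases the largest normal solvable subgroup of $N$ is infinite and normal in $G$. The theorem of Franks and Handel shows that $G$ is virtually abelian.

**Case 3: all elements of $N_0$ have zero entropy, and $M$ has positive genus.** By (F1), $N_0$ is trivial. Since $[G,N]\subset N\cap\mathcal H$, the subgroup $N$ is central.

No $f\in G\cap\mathcal H$ has positive entropy. Otherwise its centralizer would contain $N\times\langle f\rangle$, which is not virtually cyclic, contrary to (F3). If $G\cap\mathcal H$ is trivial, then $G$ is abelian. If not, it is a normal subgroup whose elements have zero entropy, and it contains a twisting element by (F1). Proposition 3.2 applies to this subgroup. ∎

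*Proof of Corollary B.* Suppose the group $G$ does not contain $F_2$, and put $G_1=G\cap\mathrm{Symp}^\omega(M)$. Either $G_1$ is finite, or Theorem A applies with $G_1$ as both the group and the normal subgroup. So $G_1$ is virtually solvable.

The quotient $G/G_1$ embeds in the mapping class group of $M$. It does not contain $F_2$, since free subgroups lift. It is therefore virtually solvable by the Tits alternative for mapping class groups [I, Mc]. An extension of one virtually solvable group by another is virtually solvable. ∎
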